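\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\title[Mean-field limit with integrable forces]{The mean-field limit of Vlasov--Fokker--Planck equations with integrable forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Vlasov--Fokker--Planck equation from stochastic particle systems with a merely integrable force $K$, in any dimension and for as long as the limiting field stays bounded. No sign or potential structure is needed, only a velocity moment, which is automatic for repulsive potentials. If $K\in L^p$ with $p>1$, the limit holds for all chaotic data with bounded entropy per particle. For independent data it holds for $K\in L^1$, with an explicit rate in total variation that is $O(N^{1-p})$ when $K\in L^p$, $1<p\le2$. An example shows that our estimate is sharp up to a logarithm. The results cover repulsive Riesz forces without cut-off in the whole integrable range.
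\end{abstract}

\maketitle

\section{Introduction}

How singular can a pair force be before the mean-field description of Newton's equations breaks down? The limiting equation sees the force only through a convolution, so it makes sense for every integrable kernel. We show that, with diffusion in velocity, integrability and a velocity moment are also enough to derive it.

We study the system
\begin{equation}\label{Npart}
dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j\ne i}K_N(X_i-X_j)\,dt+\sigma\,dW_i,\qquad 1\le i\le N,
\end{equation}
with positions in the unit torus $\Pi^d$, velocities in $\R^d$, and a fixed $\sigma>0$. The $W_i$ are independent Brownian motions, independent of the initial data. The $K_N$ are smooth approximations of a kernel $K$. Our estimates do not use their smoothness, and the regularization can then be removed at fixed $N$ (subsection~\ref{nocut}).

The guiding examples are the Riesz forces
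\begin{equation}\label{riesz}
K=-\nabla\phi,\qquad \phi(x)=\alpha|x|^{-s}+\text{smooth correction},\qquad 0\le s<d-1,
\end{equation}
where $|x|^{-s}$ is read as $-\log|x|$ if $s=0$. This is exactly the range in which $K$ is integrable. The force is repulsive if $\alpha>0$, and Coulombian if $s=d-2$. The expected limit is
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+(K\star\rho)\cdot\nabla_vf=\frac{\sigma^2}2\Delta_vf,\qquad \rho=\int_{\R^d}f\,dv .
\end{equation}

The limit is classical for Lipschitz forces \cite{Sz}, and was obtained for bounded forces in \cite{JW16}. Our starting point is the theorem of Bresch, Jabin and Soler \cite{BJS}. It treats $K=-\nabla\phi\in L^p$, $p>1$, with $\phi\ge0$ and $e^{\theta\phi}$ integrable, on a short time interval, for chaotic data whose $k$-th marginal is bounded by $M^k$.

Two lines of work have followed. The first allows general kernels but needs more integrability. Bresch, Duerinckx and Jabin \cite{BDJ} treated $K\in L^2$ by duality. Duerinckx and Jabin \cite{DJ} went far enough below $L^2$ to include the two-dimensional Coulomb force of either sign, even for $\sigma=0$. See also \cite{HZZ} for kernels in a Kato class, and \cite{NN} for sub-Coulomb forces in dimension $3$ with vanishing noise.

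The second line concerns repulsive Riesz forces with $s<d/2$ and independent data. Feng and Wang \cite{FW} obtained the limit for short times, and Jiang and Wu \cite{JW} on any interval of regularity, with a rate that deteriorates with time. For the repulsive Coulomb force in dimension $3$, a uniform in time result with an almost first order rate is given in \cite{JQWZ}. For the deterministic problem in dimension $3$ we refer to \cite{HL,Newt}. To our knowledge, the long-time problem was open for general kernels in $L^p$ with $p$ near $1$. For independent data, the range $d/2\le s<d-1$ was open even for short times; it contains the Coulomb force in every dimension $d\ge4$.

We use two separate arguments. The first freezes the smooth part of the force by a change of measure, as in the theory of large deviations \cite{DG}, and expands the dynamics in the remainder, which is small in $L^p$. The expansion is in cumulants of evolution operators, in the spirit of \cite{GRS}, and yields a superexponential estimate of the kind familiar from hydrodynamic limits \cite{GPV}. The second is a cavity argument, an idea borrowed from spin glasses \cite{Ta}: we compare the system with a smaller one accompanied by independent mean-field particles. The resulting functional is a classical relative of Pickl's counting functional \cite{Pi}. In both arguments the diffusion absorbs one velocity derivative, as it does in \cite{La,BJS}.

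Section~\ref{results} states the theorems and the two estimates behind them, and discusses their limitations. Section~\ref{proofs} contains the proofs.

\section{Main results}\label{results}

\subsection{The new results}

We write $z=(x,v)\in D=\Pi^d\times\R^d$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The law $f_N$ of \eqref{Npart} is always assumed symmetric, and $f_{k,N}$ is its $k$-particle marginal. We call $f$ a \emph{bounded-field solution} on $[0,T]$ if it is a weakly continuous family of probability densities solving \eqref{vlasov} in distributions, with $f(0)=f^0$ and
\[
\bar E:=K\star\rho\in L^\infty([0,T]\times\Pi^d).
\]
The time $T<\infty$ is arbitrary, and no smoothness of $f$ is required.

\begin{theorem}\label{main}
Let $p>1$ and $K_N\to K$ in $L^p(\Pi^d)$. Let $f^0$ be bounded with finite velocity moments of all orders, and let $f$ be a bounded-field solution on $[0,T]$. Assume that $f^0_{k,N}\to(f^0)^{\otimes k}$ weakly as measures for each $k$, that
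\begin{equation}\label{ent0}
\sup_N\frac1N\int f_N^0\log f_N^0<\infty,
\end{equation}
and that
\begin{equation}\label{kin}
\sup_N\sup_{t\le T}\E|V_1(t)|^2<\infty .
\end{equation}
Then $f_{k,N}(t)\to f(t)^{\otimes k}$ weakly in $L^1(D^k)$ for every $k$ and every $t\le T$.
\end{theorem}

For independent data we reach $p=1$, obtain a rate, and need only a logarithmic moment. For $n\le N$, let $g_n$ be the law of the system made of the first $n$ particles alone, still with coupling $1/N$. Thus $g_N=f_N$. Set
\[
\ell_N=1+\max_{n\le N}\,\sup_{t\le T}\int g_n(t)\log\langle v_1\rangle,\qquad
\omega_N=\frac1N+\|K_N-K\|_{L^1}+\int_{\Pi^d}\min\Big(\frac{|K_N|^2}N,\sqrt{\ell_N}\,|K_N|\Big).
\]

\begin{theorem}\label{quant}
Let $K\in L^1(\Pi^d)$, $f^0\le C_0\langle v\rangle^{-d-1}$ and $f_N^0=(f^0)^{\otimes N}$. Let $f$ be a bounded-field solution on $[0,T]$. Then, for $1\le k\le N$,
\[
\sup_{t\le T}\|f_{k,N}(t)-f(t)^{\otimes k}\|_{L^1}\le C\,k^3\,\omega_N ,
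\]
where $C$ depends only on $d,\sigma,T,C_0$ and on upper bounds for $\|K\|_{L^1}$ and $\|\bar E\|_{L^\infty}$.
\end{theorem}

If $\ell_N$ is bounded and $K_N\to K$ in $L^1$, then $\omega_N\to0$ by dominated convergence. For $1\le p\le2$, the integral in $\omega_N$ is at most
\begin{equation}\label{Lprate}
N^{1-p}\,\ell_N^{1-p/2}\,\|K_N\|_{L^p}^p .
\end{equation}
The moment conditions are automatic for a large class of potentials.

\begin{corollary}\label{pot}
Let $K=-\nabla\phi\in L^1$, where $\phi$ is even and $\int e^{\theta\max(-\phi,0)}<\infty$ for some $\theta>0$. Let $f_N$ be a solution without cut-off with bounded initial energy, in the sense of subsection~\ref{nocut}.

{\rm(i)} If $K\in L^p$ with $p>1$, Theorem~\ref{main} holds for $f_N$ without assuming \eqref{kin}.

{\rm(ii)} If $f$ and $f_N^0$ are as in Theorem~\ref{quant}, then
\[
\sup_{t\le T}\|f_{k,N}(t)-f(t)^{\otimes k}\|_{L^1}\le Ck^3\Big(\frac1N+\int_{\Pi^d}\min\Big(\frac{|K|^2}N,|K|\Big)\Big)\longrightarrow0 .
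\]
\end{corollary}

This covers all the repulsive forces \eqref{riesz}, and the attractive one with $s=0$. The rate is $N^{1-d/(s+1)}$ if $s+1>d/2$, $N^{-1}\log N$ if $s+1=d/2$, and $N^{-1}$ otherwise. For a completely general force, an extremely small regularization replaces the moment condition. Let $\chi_\eps$ be an even, nonnegative mollifier at scale $\eps$.

\begin{corollary}\label{gen}
In Theorem~\ref{quant}, take any $K\in L^p$ with $1<p<2$, and $K_N=K\star\chi_{\eps_N}$ with $\eps_N\to0$. Then $\omega_N\to0$ as soon as $\log(1/\eps_N)=o(N^{2(p-1)/(2-p)})$. For the gravitational force in dimension $3$, it suffices that $\log(1/\eps_N)=o(N^2)$.
\end{corollary}

Theorem~\ref{quant} is sharp up to a logarithm.

\begin{proposition}\label{sharp}
Let $d\ge2$ and let $f^0$ be uniform on $\Pi^d\times\{|v|<1\}$. Let $\phi_0(x)=e^{-1/(1-|x|^2)}\one_{|x|<1}$ and $K=K_N=-\nabla[N\phi_0(x/r)]$, where $r=r_N$ is such that $\varpi:=Nr^{d-1}\in[1/N,1]$. Then $\|K_N\|_{L^1}=c\,\varpi$ and $\omega_N\le C\varpi$. For independent data and large $N$,
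\[
\sup_{t\le T}\|f_{1,N}(t)-f(t)\|_{L^1}\ge \frac{c\,\varpi}{\log(2/\varpi)} .
\]
\end{proposition}

Here $\bar E=0$, so $f$ does not depend on $N$. The choice $\varpi=1$ is the Boltzmann--Grad scaling. It shows that the mean-field limit can fail for kernels that are only bounded in $L^1$. For $1<p\le2d/(d+1)$, the choice $r=N^{-p/(d-p)}$ gives kernels bounded in $L^p$ and $\varpi=N^{-(p-1)d/(d-p)}$. Hence, for $1<p<2$, no exponent better than $p-1$ holds on bounded sets of $L^p$ in all dimensions.

\subsection{New stability estimates}

Let $w(z)=c_d\langle v\rangle^{-d-1}$ be normalized to have mass one. For a bounded field $E(t,x)$, let $P^E_{s,t}(y,z)$ be the transition density of $dX=V\,dt$, $dV=E(t,X)\,dt+\sigma\,dW$. Theorem~\ref{main} rests on the fact that an interaction which is small in $L^p$ is negligible on the exponential scale.

\begin{proposition}\label{cluster}
Let $p>1$ have conjugate exponent $p'\ge16d$. Given $t\in(0,T]$ and $A,L,\eta>0$, there is $\eps>0$ such that the following holds for all $N$. Let $J$ be smooth with $\|J\|_{L^p}\le\eps$. Let $E=E_1+E_2$ be continuous, and smooth in $x$ uniformly in time, with $|E_1|\le L$ and $\sup_s\|E_2(s)\|_{L^p}\le A$. Let $F$ solve the forward equation of the $N$-particle system with forces
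\begin{equation}\label{aux}
E(s,X_i)+\frac1N\sum_{j\ne i}J(X_i-X_j),
\end{equation}
with initial datum $0\le F^0\le e^{AN}w^{\otimes N}$. Then, for every measurable $\varphi:D\to[-1,1]$,
\begin{equation}\label{expbound}
\int_{\{\sum|v_i|^2\le AN\}}e^{\sum_i\varphi(z_i)}F(t)\le e^{-2N}+e^{\eta N}\int e^{\sum_i\psi(y_i)}F^0 ,
\end{equation}
where
\[
\psi(y)=\int P^{E_1}_{0,t}(y,z)\,(e^{\varphi(z)}-1)\,dz+3a_t(y),\qquad
a_t(y)=\int_0^t\!\!\int|E_2\cdot\nabla_vP^{E_1}_{0,s}(y,z)|\,dz\,ds .
\]
\end{proposition}

Theorem~\ref{quant} rests on the fact that a few particles are almost independent of all the others taken together.

\begin{proposition}\label{cavity}
In the setting of Theorem~\ref{quant}, for $n,k\ge1$ with $n+k\le N$,
\[
\sup_{t\le T}\int\frac{(g_{n+k}-f^{\otimes k}\otimes g_n)^2}{g_{n+k}+f^{\otimes k}\otimes g_n}\le Ck(N-n)\,\omega_N .
\]
\end{proposition}

We comment on the scope of these results.

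\smallskip
$\bullet$ \emph{Comparison with \cite{BJS}.} The hypotheses on the kernel and the data made there imply those of Corollary~\ref{pot}(i). Indeed, $f_N^0\le M^N$ gives \eqref{ent0}, and the Gaussian moment and the integrability of $e^{\theta\phi}$ bound the initial energy. We remove the short time restriction and the exponential integrability of $\phi$, and an entropy bound replaces the bounds on all marginals. Under \eqref{kin}, the sign and the potential structure are also unnecessary.

\smallskip
$\bullet$ \emph{Particular kernels.} Our rate uses only the size of $K$. For the repulsive Coulomb force in dimension $3$ it is $N^{-1/2}$ on bounded time intervals, which is weaker than the result of \cite{JQWZ}.

\smallskip
$\bullet$ \emph{What is not proved.} We work on the torus, and we need $\sigma>0$. The endpoint $p=1$ is obtained only for independent data. We do not know how to bound $\ell_N$ uniformly in the cut-off for every kernel. In particular, the three-dimensional gravitational system is treated with a softening length such as $e^{-N}$, but not with none.

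\subsection{Solutions without cut-off}\label{nocut}

Let $K=-\nabla\phi$ and $\phi_\eps=\phi\star\chi_\eps$. Let $f_N^\eps$ be the law of \eqref{Npart} with kernel $-\nabla\phi_\eps$ and initial datum $f_N^0$. A \emph{solution without cut-off} is a weak limit $f_N(t)$, for all $t\le T$, of $f_N^\eps(t)$ along a sequence $\eps\to0$, with $N$ fixed. It has \emph{bounded initial energy} if
\[
\sup_N\,\limsup_{\eps\to0}\int\big(|v_1|^2+\phi_\eps(x_1-x_2)\big)f^0_{2,N}<\infty .
\]
For the data of Theorem~\ref{quant}, this holds as soon as $\int|v|^2f^0<\infty$.

If $f_N^0$ is bounded, such limits exist by the maximum principle and the energy bound of subsection~\ref{last}, and they solve the Liouville equation in distributions. Approximation is also how entropy solutions are constructed in \cite{BJS}; we make no claim about other weak solutions. For the repulsive forces \eqref{riesz}, the energy prevents collisions, and $f_N$ is simply the law of the unique strong solution with $K_N=K$.

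\section{Proof of the main results}\label{proofs}

We set $\nu=\sigma^2/2$, and $\nabla_V$ is the gradient in all the velocities present. Constants never depend on $N$ unless indicated.

\subsection{Linear estimates}

Let $Q_t(y,z)$ be the transition density for $E=0$ with $2\sigma$ in place of $\sigma$. From the Gaussian formula, for $t\le T$,
\begin{equation}\label{Q}
Q_t\le Ct^{-2d},\qquad \int w(y)Q_t(y,z)\,dy\le Cw(z).
\end{equation}
The next lemma is standard; see \cite{LRR} for a similar parametrix argument.

\begin{lemma}\label{gauss}
If $E(t,x)$ is measurable and $|E|\le L$, then, with $y=(x',v')$ and $0\le s<t\le T$,
\[
P^E_{s,t}+\sqrt{t-s}\,\big(|\nabla_{v'}P^E_{s,t}|+|\nabla_vP^E_{s,t}|\big)\le C_LQ_{t-s}.
\]
Solutions in $L^\infty_tL^1$ of the forward equation, with a source, are given by Duhamel's formula.
\end{lemma}

\begin{proof}
For $E=0$ the bound follows from the Gaussian formula. In general, expand $P^E$ in its Duhamel series around $P^0$. The $n$-th term contains $n+1$ free kernels and $n$ operators $E\cdot\nabla_v$. As $E$ does not depend on $v$, these derivatives can all be placed on forward variables, or all on backward variables. In either case one kernel is left free to receive an additional derivative. By the semigroup property of $Q$, the gradients of this term are bounded by $C^{n+1}L^n(t-s)^{(n-1)/2}Q_{t-s}/\Gamma(\frac{n+1}2)$, and the term itself similarly. These bounds are summable. Finally, a solution with zero data and no source satisfies $\|g(t)\|_{L^1}\le C\int_0^t(t-s)^{-1/2}\|g(s)\|_{L^1}ds$, so it vanishes.
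\end{proof}

Put $\tilde f(t)=\int f^0(y)Q_t(y,\cdot)\,dy$ and $\tilde\rho=\int\tilde f\,dv$. Then
\begin{equation}\label{fbound}
f+\sqrt t\,|\nabla_vf|\le C\tilde f .
\end{equation}
In Theorem~\ref{main}, $\tilde f$ is bounded with bounded moments of all orders, so $\tilde\rho\in L^\infty_tL^q_x$ for all $q<\infty$. In Theorem~\ref{quant}, $\tilde f\le Cw$ by \eqref{Q}.

The forces do not depend on the velocities, so the entropy inequality holds:
\begin{equation}\label{entropy}
\int g_n\log g_n(t)+\nu\int_0^t\!\!\int\frac{|\nabla_Vg_n|^2}{g_n}\le\int g_n\log g_n(0).
\end{equation}
We also use the superadditivity of relative entropy,
\begin{equation}\label{super}
\mathcal H(f_{k,N}|w^{\otimes k})\le\lfloor N/k\rfloor^{-1}\,\mathcal H(f_N|w^{\otimes N}).
\end{equation}

\subsection{The cluster expansion: proof of Proposition~\ref{cluster}}

Fix initial points $Y=(y_1,\dots,y_N)$. Let $h_i(s,z_i)=P^{E_1}_{0,s}(y_i,z_i)$ and $h_B=\prod_{i\in B}h_i$ for $B\subset[N]=\{1,\dots,N\}$. Define
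\begin{align*}
D_{ij}&=\tfrac1N\big(J(x_i-x_j)\cdot\nabla_{v_i}+J(x_j-x_i)\cdot\nabla_{v_j}\big),\\
\cL_B&=\partial_s+\sum_{i\in B}\big(v_i\cdot\nabla_{x_i}+E(x_i)\cdot\nabla_{v_i}-\nu\Delta_{v_i}\big)+\sum_{\{i,j\}\subset B}D_{ij}.
\end{align*}
Given $\zeta\in\R^N$, we define functions $u_B$ of the variables in $B$ by induction. Let $u_\emptyset=1$. For $B\ne\emptyset$, let $u_B(0)=0$ and
\begin{equation}\label{uB}
\begin{split}
\cL_Bu_B={}&-\sum_{i\in B}(E_2\cdot\nabla_{v_i}h_i)\,u_{B\setminus i}-\sum_{i\in B}\zeta_i\sum_{j\in B\setminus i}D_{ij}(h_iu_{B\setminus i})\\
&-\sum_{\{i,j\}\subset B}\zeta_i\zeta_j\,D_{ij}(h_ih_j)\,u_{B\setminus\{i,j\}} .
\end{split}
\end{equation}
The fields $E_2$ and $J$ are bounded. Lemma~\ref{gauss} in dimension $d|B|$ therefore gives inductively $s^{-1/2}|u_B|+|\nabla_Vu_B|\le C'\prod_{i\in B}Q_s(y_i,z_i)$, with a constant $C'$ depending on all the data. This justifies the manipulations below. Set
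\[
F^\zeta=\sum_{B\subset[N]}u_B\,h_{[N]\setminus B}.
\]
Since $u_B$ depends only on $(\zeta_i)_{i\in B}$ and is affine in each of them, inclusion--exclusion gives
\begin{equation}\label{moebius}
F^\zeta=\sum_{S\subset[N]}\mathcal C_S\prod_{i\in S}\zeta_i,\qquad \mathcal C_S=\sum_{I\subset S}(-1)^{|S\setminus I|}F^{\one_I}.
\end{equation}
We estimate the terms of low and high degree in different ways.

\medskip
\noindent1) \emph{Low degrees.} Take $\zeta=\one_I$. For $M\subset[N]\setminus I$, set $\Theta_M=\sum_{B'\subset I}u_{B'\cup M}\,h_{I\setminus B'}$, so that
\[
F^{\one_I}=\sum_{M\subset[N]\setminus I}\Theta_M\,h_{[N]\setminus(I\cup M)}.
\]
Apply $\cL_{I\cup M}$ to the term $u_Bh_{I\setminus B}$, where $B=B'\cup M$. Besides $(\cL_Bu_B)h_{I\setminus B}$, we obtain three kinds of terms: $E_2\cdot\nabla_{v_i}$ with $i\in I\setminus B$; $D_{ij}$ with $i\in I\setminus B$ and $j\in B$; and $D_{ij}$ with $i,j\in I\setminus B$. They cancel the corresponding sources in \eqref{uB} for $B\cup\{i\}$ and $B\cup\{i,j\}$. What remains is
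\[
\cL_{I\cup M}\Theta_M=-\sum_{i\in M}(E_2\cdot\nabla_{v_i}h_i)\,\Theta_{M\setminus i}.
\]
Thus $\Theta_\emptyset$ is the transition density of the subsystem $I$. Taking $I=[N]$ shows that $F(t)=\int F^0(Y)\sum_S\mathcal C_S(t)\,dY$.

For $M\neq\emptyset$ we have $\Theta_M(0)=0$. By $L^1$ contraction and induction, $\|\Theta_M(s)\|_{L^1}\le\prod_{i\in M}a_s(y_i)$. Since $\psi\ge-1$, it follows that
\[
\int e^{\sum\varphi(z_i)}|F^{\one_I}(t)|\,dZ\le e^{|I|}\prod_{i\notin I}(1+\psi(y_i))\le e^{2|I|}e^{\sum_i\psi(y_i)}.
\]
Choose $\delta=\delta(\eta)>0$ such that $\sum_{n\le\delta N}\binom Nn(2e^2)^n\le e^{\eta N}$ for all $N$. By \eqref{moebius}, the terms with $|S|\le\delta N$ contribute at most the last term of \eqref{expbound}.

\medskip
\noindent2) \emph{High degrees.} For a function of $(y_i,z_i)_{i\in B}$, let $\|\cdot\|$ be the $L^p$ norm with respect to $\prod_{i\in B}w(y_i)\,dy_i\,dz_i$.

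Suppose that $\cL_Bu=\mathcal S$ and $u(0)=0$. Multiply by $|u|^{p-2}u$ and use H\"older's inequality $\|\nabla_Vu\|^2\le\|u\|^{2-p}\int|u|^{p-2}|\nabla_Vu|^2$. This gives
\[
\frac d{ds}\|u\|+\nu(p-1)\frac{\|\nabla_Vu\|^2}{\|u\|}\le\|\mathcal S\| .
\]
By Young's inequality, for every nonnegative $c\in L^2(0,T)$,
\begin{equation}\label{energy}
\|u(\tau)\|+\int_0^\tau c\,\|\nabla_Vu\|\le\int_0^\tau\Big(\|\mathcal S\|+\frac{c^2}{4\nu(p-1)}\|u\|\Big).
\end{equation}
In this form the estimate extends by density to all $\mathcal S\in L^1_sL^p$.

By Lemma~\ref{gauss}, \eqref{Q} and $2d/p'\le1/8$, we have, uniformly in $x_i$,
\[
\Big(\iint w(y_i)\,h_i^p\,dy_i\,dv_i\Big)^{1/p}\le Cs^{-1/8},\qquad
\Big(\iint w(y_i)\,|\nabla_{v_i}h_i|^p\,dy_i\,dv_i\Big)^{1/p}\le Cs^{-5/8}.
\]
Since $p\le2$, Minkowski's inequality also gives $\sum_j\|\nabla_{v_j}u\|\le\sqrt N\|\nabla_Vu\|$. Let $u$ depend on the variables in $B$ and let $i\notin B$. Integrating first in $(y_i,v_i)$ and then in $x_i$, we find
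\begin{align*}
\|(E_2\cdot\nabla_{v_i}h_i)u\|&\le CAs^{-5/8}\|u\|,\qquad\qquad \|D_{ij}(h_ih_j)\|\le C\eps N^{-1}s^{-3/4},\\
\Big\|\sum_{j\in B}D_{ij}(h_iu)\Big\|&\le C\eps\big(s^{-5/8}\|u\|+s^{-1/8}N^{-1/2}\|\nabla_Vu\|\big).
\end{align*}

Let $u_{B,n}$ be the part of degree $n$ of the polynomial $u_B$, evaluated at $\zeta=(1,\dots,1)$. Let $\mathcal S_{B,n}$ be its source in \eqref{uB}. For $\lambda\ge1$ put
\[
\Sigma=\sum_{B,n}\lambda^n\|u_{B,n}\|,\qquad \Sigma'=\sum_{B,n}\lambda^n\|\nabla_Vu_{B,n}\|.
\]
There are at most $N$ choices for the added index $i$ and $N^2$ for the added pair. So, if $\lambda^2\eps\le1$,
\[
\sum_{B,n}\lambda^n\|\mathcal S_{B,n}\|\le C_1Ns^{-3/4}\,\Sigma+C_1\sqrt N\,s^{-1/8}\,\Sigma',
\]
with $C_1$ independent of $\lambda$. We sum \eqref{energy} with $c=C_1\sqrt Ns^{-1/8}$. The terms in $\Sigma'$, which are finite by induction on $|B|$, cancel. We are left with $\Sigma(\tau)\le1+CN\int_0^\tau s^{-3/4}\Sigma\,ds$, and hence $\Sigma(t)\le e^{CN}$.

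As $\|h_i(t)\|\le Ct^{-1/8}$, the remainder $R=\sum_{|S|>\delta N}\mathcal C_S(t)$ satisfies $\|R\|\le C^N\lambda^{-\delta N}$. The set $\Omega=\{\sum|v_i|^2\le AN\}\subset D^N$ has volume at most $C^N$. By H\"older's inequality,
\[
\int F^0(Y)\int_\Omega e^{\sum\varphi(z_i)}|R|\,dZ\,dY\le e^{(A+1)N}|\Omega|^{1/p'}\|R\|\le C_2^N\lambda^{-\delta N},
\]
with $C_2$ independent of $\lambda$. We choose $\lambda$ with $C_2\lambda^{-\delta}\le e^{-2}$, and then $\eps=\lambda^{-2}$. \qed

\subsection{Proof of Theorem~\ref{main}}

Decreasing $p$, we may assume that $p'\ge16d$. Let $\mu_N(t)$ be the empirical measure of the points $Z_i=(X_i,V_i)$, and $\rho_N(t)$ that of the positions.

\medskip
\noindent1) \emph{Compactness.} By \eqref{ent0}, \eqref{kin} and \eqref{entropy}, $\mathcal H(f_N(t)|w^{\otimes N})\le CN$. By \eqref{super}, the marginals are relatively weakly compact in $L^1$. In particular the initial convergence holds weakly in $L^1$. Computing the variance, we deduce that for every bounded measurable $\psi$,
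\begin{equation}\label{lln}
\langle\mu_N(0),\psi\rangle\to\int\psi f^0\quad\text{in probability.}
\end{equation}

Fix a dense sequence $(t_n)$ in $(0,T]$ that contains the time at which we want the convergence. For $A\ge1$, let $\mathcal G$ be the event on which
\[
f_N^0(Z(0))\le e^{AN}w^{\otimes N}(Z(0)),\qquad \int_0^T\sum_i|V_i|^2\le AN,\qquad \sum_i|V_i(t_n)|^2\le2^nAN\ \ \text{for all }n .
\]
Markov's inequality gives $\PP(\mathcal G^c)\le C/A$. On $\mathcal G$, the Wasserstein distance satisfies $W_1(\rho_N(t),\rho_N(s))\le\sqrt{A|t-s|}$. So $\rho_N$ lies in a fixed compact subset of $\mathcal X=C([0,T];\mathcal P(\Pi^d))$.

\medskip
\noindent2) \emph{Freezing the smooth part of the force.} Let $\varrho\in\mathcal X$, let $E_1$ be measurable with $|E_1|\le L$, and let $|\varphi|\le1$. Write $f^{E_1}(t)=\int f^0(y)P^{E_1}_{0,t}(y,\cdot)\,dy$ and
\[
\Gamma_t=\int(e^\varphi-1)f^{E_1}(t)+3C_L\int_0^ts^{-1/2}\int_{\Pi^d}|K\star\varrho_s-E_1|\,\tilde\rho_s\,dx\,ds .
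\]
We claim that for $t=t_n$ and $\eta\in(0,1)$, there is a neighborhood $U$ of $\varrho$ such that
\begin{equation}\label{claim}
\PP\big(\mathcal G,\ \rho_N\in U,\ \langle\mu_N(t),\varphi\rangle\ge\Gamma_t+\eta\big)\to0 .
\end{equation}

Take $\eps$ from Proposition~\ref{cluster}, with $2^nA+\|K\|_{L^p}+L+1$ in place of $A$ and $\eta/4$ in place of $\eta$. Choose a smooth kernel $K^\flat$, independent of $N$, with $\|K-K^\flat\|_{L^p}<\min(\eps,1)$. Put
\[
J=K_N-K^\flat,\qquad E=K^\flat\star\varrho,\qquad E_2=E-E_1 .
\]
The proposition applies for large $N$, and its function $\psi$ is bounded and independent of $N$. By Lemma~\ref{gauss}, and because $\tilde\rho\in L^\infty_tL^{p'}$, we have $\int\psi f^0\le\Gamma_t+\eta/4$ if $K^\flat$ was chosen close enough to $K$.

Let $F^0$ be the restriction of $f_N^0$ to the set where $f_N^0\le e^{AN}w^{\otimes N}$ and $\sum_i\psi(y_i)\le(\Gamma_t+\eta/2)N$. By \eqref{lln}, the second condition fails with vanishing probability. Let $\PP'$ and $\mathbb Q$ be the path measures of \eqref{Npart} and \eqref{aux}, both started from $F^0$. Let
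\[
\mathcal A=\Big\{\sum_i|V_i(t)|^2\le2^nAN,\ \ \langle\mu_N(t),\varphi\rangle\ge\Gamma_t+\eta\Big\}.
\]
Since $\Gamma_t\ge-1$, \eqref{expbound} and Markov's inequality give $\mathbb Q(\mathcal A)\le2e^{-\eta N/4}$.

The forces on particle $i$ in the two systems differ by $K^\flat\star(\rho_N-\varrho)(X_i)-K^\flat(0)/N$. For any $\kappa>0$, this is at most $\kappa$ on $\{\rho_N\in U\}$ if $U$ is small and $N$ is large. On that event, the square of the Girsanov density is at most $e^{NT\kappa^2/\sigma^2}$ times an exponential martingale. The Cauchy--Schwarz inequality yields
\[
\PP'(\mathcal A,\ \rho_N\in U)\le\mathbb Q(\mathcal A)^{1/2}\,e^{NT\kappa^2/(2\sigma^2)} .
\]
Taking $\kappa$ small proves \eqref{claim}.

\medskip
\noindent3) \emph{Identification of the limit.} Suppose that $\limsup_N\PP(\mathcal G,\rho_N\in U)>0$ for every neighborhood $U$ of some $\varrho\in\mathcal X$. We show that $\varrho=\rho$. By \eqref{claim} and continuity in time,
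\begin{equation}\label{limineq}
\int\varphi\,d\varrho_t\le\Gamma_t\qquad\text{for all }t\le T\text{ and all continuous }\varphi=\varphi(x)\text{ with }|\varphi|\le1 .
\end{equation}
We choose
\[
L=4\sup_{t\le T}\big\||K|\star(\rho_t+\tilde\rho_t)\big\|_{L^\infty},\qquad E_1=(K\star\varrho)\,\one_{|K\star\varrho|\le L}.
\]
Assume that $\varrho_s=\rho_s$ for $s<t_*$, which is vacuous if $t_*=0$. Then $E_1=\bar E$ before $t_*$, and
\begin{equation}\label{duh}
f^{E_1}(t)-f(t)=-\int_{t_*}^t\!\!\int\big[(E_1-\bar E)\cdot\nabla_vf\big](s,y)\,P^{E_1}_{s,t}(y,\cdot)\,dy\,ds .
\end{equation}
By Lemma~\ref{gauss} and \eqref{fbound}, this is bounded in absolute value by $C\sqrt{t-t_*}\,\tilde f(t)$. So there is $\tau>0$, independent of $t_*$, such that $\rho^{E_1}:=\int f^{E_1}dv\le\rho+\tilde\rho$ on $\mathcal I=[0,\min(T,t_*+\tau)]$.

Consider the positive measure $\alpha_t=(\varrho_t-2\rho_t-2\tilde\rho_t)_+$, and let $m(t)$ be its mass. We have $|K\star\varrho|\le L/2+|K|\star\alpha$, and therefore $|K\star\varrho-E_1|\le2|K|\star\alpha$. Take the supremum in \eqref{limineq} over $0\le\varphi\le1$, using $e^\varphi-1\le2\varphi$. This gives
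\[
m(t)\le C\int_0^ts^{-1/2}\,\|K\|_{L^p}\|\tilde\rho_s\|_{L^{p'}}\,m(s)\,ds,\qquad t\in\mathcal I .
\]
Hence $m=0$ and $E_1=K\star\varrho$ on $\mathcal I$, and the last term of $\Gamma_t$ vanishes there. Applying \eqref{limineq} to small multiples of $\pm\varphi$ gives $\varrho=\rho^{E_1}$ on $\mathcal I$. Now \eqref{duh} and \eqref{fbound} yield
\[
\|\varrho_t-\rho_t\|_{L^1}\le C\int_0^ts^{-1/2}\|\varrho_s-\rho_s\|_{L^1}\,ds ,
\]
so $\varrho=\rho$ on $\mathcal I$. Finitely many such steps reach $T$.

\medskip
\noindent4) \emph{Conclusion.} By compactness and step 3, $\PP(\mathcal G,\rho_N\notin U)\to0$ for every neighborhood $U$ of $\rho$. Apply \eqref{claim} with $\varrho=\rho$, $E_1=\bar E$ and small multiples of $\pm\varphi$, and then let $A\to\infty$. We find that $\langle\mu_N(t),\varphi\rangle\to\int\varphi f(t)$ in probability for every bounded $\varphi$. By symmetry, $f_{k,N}(t)$ converges to $f(t)^{\otimes k}$ against products of bounded functions. By step 1, it converges weakly in $L^1$. \qed

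\subsection{The cavity estimate: proof of Proposition~\ref{cavity}}

We write $\omega=\omega_N$, $\ell=\ell_N$ and $m=N-n\ge k$. We may assume that $\omega\le1$, so that $\|K_N\|_{L^1}\le C$. Split $K_N=K^\flat+K^\sharp$ with $K^\flat=K_N\one_{|K_N|\le N\sqrt\ell}$. Then
\begin{equation}\label{split}
N^{-1}\|K^\flat\|_{L^2}^2+\sqrt\ell\,\|K^\sharp\|_{L^1}\le\omega .
\end{equation}
Since $\int g_n\log g_n\ge\int g_n\log w^{\otimes n}\ge-Cn\ell$, the inequality \eqref{entropy}, symmetry and Cauchy--Schwarz give
\begin{equation}\label{fisher}
\int_0^T\|\nabla_{v_1}g_n\|_{L^1}\,dt\le C\sqrt\ell .
\end{equation}

\medskip
\noindent1) \emph{A differential identity.} Let $F=g_{n+k}$ and $G=f^{\otimes k}\otimes g_n$. We call the particles $i\le k$ \emph{tagged} and the particles $j>k$ the \emph{bath}. Let $\cL$ and $\bar\cL$ be the forward operators, including $\partial_t$, for which $\cL F=0$ and $\bar\cL G=0$. Then $\cL=\bar\cL+b\cdot\nabla_V$, where
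\begin{gather*}
b_i=\ee(x_i)+\frac1N\sum_{l\le k,\,l\ne i}K_N(x_i-x_l),\qquad b_j=\frac1N\sum_{i\le k}K_N(x_j-x_i),\\
\ee(x)=\frac1N\sum_{j>k}K_N(x-x_j)-\bar E(x).
\end{gather*}
Define $b^\flat$ by replacing $K_N$ with $K^\flat$ and $\ee$ with $\ee\one_{|\ee|\le1}$ in the first line, and let $b^\sharp=b-b^\flat$. Neither depends on the velocities.

Put $u=F/G$ and
\[
\Phi(u)=\frac{(u-1)^2}{u+1},\qquad \Psi(u)=u\Phi'(u)-\Phi(u)=\frac{(3u+1)(u-1)}{(u+1)^2},\qquad H=G\,\Phi(u).
\]
We have $|\Psi|\le3$, $\Psi'=u\Phi''$ and $0\le u^2\Phi''\le2$. The quantity to be bounded is $\cD_{n,k}=\int H$. The chain rule gives
\begin{equation}\label{chain}
\cL H=-\Psi\,b\cdot\nabla_VG-\nu G\Phi''|\nabla_Vu|^2=-\dv_V(\Psi Gb^\flat)+\mathcal S,
\end{equation}
where, by Young's inequality,
\begin{align*}
\mathcal S&=Gu\Phi''\,b^\flat\cdot\nabla_Vu-\nu G\Phi''|\nabla_Vu|^2-\Psi\,b^\sharp\cdot\nabla_VG\\
&\le\frac1{2\nu}G|b^\flat|^2+3|b^\sharp\cdot\nabla_VG| .
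\end{align*}
To justify \eqref{chain}, note that $F$ and $G$ are bounded, positive a.e.\ for $t>0$, and have time-integrable Fisher information in velocity. Also, $\cL$ has smooth coefficients and $b$ is bounded for fixed $N$. The identity thus holds for $(F+\eps,G+\eps)$ by mollification. Its quadratic term is dominated by $C(|\nabla_VF|^2/F+|\nabla_VG|^2/G)$, so we may let $\eps\to0$.

Since $0\le\cD_{n,k}(t)=\int_0^t\!\int\mathcal S$, the negative part of $\mathcal S$ is controlled by its positive part. Therefore
\begin{equation}\label{DR}
\cD_{n,k}(t)+\int_0^t\|\mathcal S\|_{L^1}\le C\int_0^t\!\!\int\big(G|b^\flat|^2+|b^\sharp\cdot\nabla_VG|\big).
\end{equation}

\medskip
\noindent2) \emph{The source terms.} Set $\Lambda(\xi)=\min(|\xi|,|\xi|^2)$, which satisfies $\Lambda(\xi+\xi')\le4\Lambda(\xi)+4\Lambda(\xi')$. Let
\[
\cE_n=\E_{g_n}\int_{\Pi^d}\Lambda(\ee(x))\,dx .
\]
Under $G$, the tagged particles are independent of each other and of the bath, and $f+\sqrt t|\nabla_vf|\le Cw$. Integrating first in a tagged variable, we obtain for $j>k$
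\[
\int G|b_j^\flat|^2\le\frac{Ck^2}{N^2}\|K^\flat\|_{L^2}^2,\qquad
\int|b_j^\sharp||\nabla_{v_j}G|\le\frac{Ck}N\|K^\sharp\|_{L^1}\|\nabla_{v_1}g_n\|_{L^1},
\]
and for $i\le k$
\[
\int G|b_i^\flat|^2\le C\cE_n+\frac{Ck^2}{N^2}\|K^\flat\|_{L^2}^2,\qquad
\int|b_i^\sharp||\nabla_{v_i}G|\le\frac C{\sqrt t}\Big(\cE_n+\frac kN\|K^\sharp\|_{L^1}\Big).
\]
We sum over $i$ and $j$ and use \eqref{split} and \eqref{fisher}. Then \eqref{DR} becomes
\begin{equation}\label{DE}
\cD_{n,k}(t)+\int_0^t\|\mathcal S\|_{L^1}\le Ck^2\omega+Ck\int_0^ts^{-1/2}\cE_n(s)\,ds .
\end{equation}

\medskip
\noindent3) \emph{The field of the bath.} Take $k=1$. We prove that
\begin{equation}\label{ED}
\cE_n\le C(\cD_{n,1}+m\omega).
\end{equation}
Define
\[
\xi_j(x)=K_N(x-x_j)-K_N\star\rho(x),\qquad S=\frac1N\sum_{j=2}^{n+1}\xi_j,\qquad S^+=S+\frac{\xi_1}N .
\]
Since $\rho$ is bounded, we have, uniformly in the remaining variables,
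\begin{equation}\label{xi}
\int|\xi_1|\,dx\le C,\qquad \int|\xi_1|\,\rho(x_1)\,dx_1\le C,\qquad N\int\Lambda(\xi_1/N)\,dx\le C\omega .
\end{equation}
Also $\|\ee-S\|_{L^1}\le Cm\omega$. It is thus enough to estimate $\Xi=\E_G\int\Lambda(S)\,dx$.

The projection $\chi(\xi)=\xi/\max(1,|\xi|)$ on the unit ball is $1$-Lipschitz, and $|\chi(\xi)|^2\le\Lambda(\xi)=\xi\cdot\chi(\xi)$. The law $F$ is symmetric in all $n+1\le N$ particles, so
\[
\E_F\Lambda(S^+)=\frac{n+1}N\,\E_F[\xi_1\cdot\chi(S^+)]\le\big|\E_F[\xi_1\cdot\chi(S)]\big|+2N\,\E_F\Lambda(\xi_1/N).
\]
Under $G$, $\xi_1$ is centered and independent of $S$. Hence $\E_F[\xi_1\cdot\chi(S)]=\E_G[(u-1)\,\xi_1\cdot\chi(S)]$.

We have $(u-1)^2\le4\Phi(u)$ for $u\le3$, and $u-1\le2\Phi(u)$ for $u\ge3$. As $|\chi|\le1$, it follows that for any $\eta>0$
\[
|u-1|\,|\chi(S)|\le\eta\Lambda(S)+C_\eta\Phi(u).
\]
Multiply by $|\xi_1|$ and integrate in $x$ and against $G$. We use the second bound of \eqref{xi} for the term in $\Lambda(S)$, and the first for the term in $\Phi(u)$. This gives
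\[
\E_F\int\Lambda(S^+)\,dx\le C\eta\,\Xi+C_\eta\cD_{n,1}+C\omega .
\]
On the other hand, $1\le2u+6\Phi(u)$ and $\int\Lambda(S)\,dx\le\|S\|_{L^1}\le C$. Therefore
\[
\Xi\le2\,\E_F\int\Lambda(S)\,dx+C\cD_{n,1}\le8\,\E_F\int\Lambda(S^+)\,dx+C\omega+C\cD_{n,1}.
\]
Taking $\eta$ small proves \eqref{ED}.

\medskip
\noindent4) \emph{Conclusion.} Gronwall's lemma, applied to \eqref{DE} with $k=1$ and \eqref{ED}, bounds $\cD_{n,1}$ and then $\cE_n$. Returning to \eqref{DE} for general $k$, we obtain on $[0,T]$
\begin{equation}\label{final}
\cE_n\le Cm\omega,\qquad \cD_{n,k}+\int_0^T\|\mathcal S\|_{L^1}\le Ckm\omega .
\end{equation}
This proves the proposition. \qed

\subsection{Proof of Theorem~\ref{quant}}

Proposition~\ref{cavity} already gives the rate $\sqrt\omega$. To remove the square root, we keep the same notation and subtract $H$ from $F$. We have
\[
F-H=\beta G,\qquad \beta=1+2\,\frac{u-1}{u+1}.
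\]
By \eqref{chain}, $\bar\cL(\beta G)=\dv_V\big(G(\Psi b^\flat-\beta b)\big)-\mathcal S$. Let $U$ be the integral of $(\beta-1)G$ over the bath variables $Z'$, and let $\bar\ee=\E_{g_n}\ee$. Then $U(0)=0$, and $U$ solves the forward equation of $k$ independent particles in the field $\bar E$, with source
\[
\sum_{i\le k}\Big(\dv_{v_i}\mathcal J_i-\bar\ee(x_i)\cdot\nabla_{v_i}f^{\otimes k}\Big)-\int\mathcal S\,dZ',\qquad
\mathcal J_i=\int G\big(\Psi b_i^\flat-\beta b_i+\ee(x_i)\big)\,dZ' .
\]

Let $\vartheta=|u-1|/(u+1)$. Then $|\Psi|+|\beta-1|\le5\vartheta$. Since $\vartheta\le1$ and $\vartheta^2\le\Phi$, we also have $\vartheta|\ee|\le\Phi+\Lambda(\ee)$. By \eqref{final},
\[
\|\mathcal J_i\|_{L^1}\le C(\cD_{n,k}+\cE_n+k/N)\le Ckm\omega .
\]
Let $\delta_n(t)$ be the $L^1$ distance between $f(t)$ and the first marginal of $g_n(t)$. Then $\|\bar\ee\|_{L^1}\le C(\delta_n+m\omega)$.

By Lemma~\ref{gauss}, the $k$-particle propagator from $s$ to $t$ maps $\dv_{v_i}\mathcal J_i$ to a function of $L^1$ norm at most $C(t-s)^{-1/2}\|\mathcal J_i\|_{L^1}$. We apply Duhamel's formula to $U$, with \eqref{fbound} and \eqref{final}, and add back $\|H\|_{L^1}=\cD_{n,k}$. This gives
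\begin{equation}\label{rec}
\Big\|\int g_{n+k}(t)\,dZ'-f(t)^{\otimes k}\Big\|_{L^1}\le C_3k^2(N-n)\,\omega+C_3k\int_0^ts^{-1/2}\delta_n(s)\,ds .
\end{equation}
For $k=1$, the left-hand side is $\delta_{n+1}(t)$. We may take $C_3\ge1$, and $\delta_1\le2\le2N\omega$. Induction on $n$ then yields
\[
\delta_n(t)\le2C_3\,(N-n+1)\,\omega\,e^{8C_3\sqrt t}.
\]
Inserting this in \eqref{rec} with $n=N-k$ proves the theorem for $k<N$. The case $k=N$ is trivial. \qed

\subsection{Proof of the corollaries and of Proposition~\ref{sharp}}\label{last}

\begin{proof}[Proof of Corollary~\ref{pot}]
For the kernel $-\nabla\phi_\eps$, It\^o's formula gives
\[
\frac d{dt}\,\E\Big[|V_1|^2+\frac{N-1}N\phi_\eps(X_1-X_2)\Big]=d\sigma^2 .
\]
By Jensen's inequality, $\int e^{\theta\max(-\phi_\eps,0)}\le C$. The variational formula for the entropy, with \eqref{super} and \eqref{entropy}, gives
\[
-\theta\,\E\phi_\eps(X_1-X_2)\le\mathcal H(f^\eps_{2,N}|w^{\otimes2})+C\le C+C\,\E\log\langle V_1\rangle .
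\]
Hence $\E|V_1(t)|^2\le C$, uniformly in $N$ and in $\eps$ small enough depending on $N$. For independent data, the same argument applies to every $g_n$ and gives $\ell_N\le C$.

For (ii), we let $\eps\to0$ in Theorem~\ref{quant} and use the lower semicontinuity of the $L^1$ norm. For (i), fix $t$, $k$ and a bounded continuous test function. Choose $\eps_N\to0$ so that its integrals against $f^{\eps_N}_{k,N}(t)$ and $f_{k,N}(t)$ differ by at most $1/N$, and apply Theorem~\ref{main}. The entropy bound on the marginals passes to the limit $\eps\to0$, and upgrades the convergence to weak $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gen}]
We always have $|V_1(t)|\le|V_1(0)|+T\|K_N\|_{L^\infty}+\sigma|W_1(t)|$, so $\ell_N\le C\log(2/\eps_N)$. The first statement follows from \eqref{Lprate}. For gravitation in dimension $3$, $|K_N|\le C|x|^{-2}$. Splitting the integral in $\omega_N$ at $|x|=N^{-1/2}\ell_N^{-1/4}$ bounds it by $C\ell_N^{1/4}N^{-1/2}$.
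\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
The potential has integral $CNr^d\le C$. The energy identity therefore bounds the second velocity moments of all subsystems. Thus $\ell_N\le C$ and $\omega_N\le C\varpi$. For the lower bound, we show that collisions populate velocities which the diffusion alone hardly reaches.

\smallskip
\noindent1) \emph{Two particles.} After dividing space and time by $r$, two particles alone scatter in the fixed potential $\phi_0$. Without noise, take orthogonal incoming velocities of length one. Choose the impact vector so that the relative velocity turns, by an angle $\gamma\in(0,\pi)$, towards the velocity of the center of mass. The first particle then leaves with squared speed $1+\sin\gamma$.

The solution depends continuously on the data and on the noise path. So there are $c_0>0$, an open set of incoming velocities of length less than one, and a spherical cap of transversal entry points, with the following property. If the noise paths stay below a small fixed threshold, the collision lasts at most $Cr$, all speeds remain bounded, and the first particle keeps a speed above $1+c_0$ afterwards. For $t\le t_0$ with $t_0$ small, there is no second collision, and the conditions on velocities and noise on $[0,t]$ have probability at least $c$.

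Given the velocities and the noise, the initial relative position is uniform. Those positions which lead to an entry through the cap before time $t/2$ fill a tube of volume at least $ctr^{d-1}$. Hence, for $Cr\le t\le t_0$, such a collision has probability at least $ctr^{d-1}$.

\smallskip
\noindent2) \emph{The other particles.} Run the pair $(1,j)$ and the remaining $N-2$ particles as two independent systems. Together they coincide with \eqref{Npart} as long as the two groups stay at distance greater than $r$. The law of the second group is invariant under translations, and its mean speeds are bounded. The $r$-neighborhood of a curve of length $l$ has volume at most $Cr^{d-1}(r+l)$. So, given a path of the pair as in step 1, the groups meet before time $t$ with probability at most $CNr^{d-1}t$. This is at most $1/2$ if $t_0$ is small.

The events that particle $1$ meets only particle $j$ are disjoint for different $j$. Summing over $j$,
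\[
\PP(|V_1(t)|>1+c_0)\ge c\,\varpi\,t,\qquad\text{whereas}\qquad\int_{|v|>1+c_0}f(t)\le Ce^{-c/t}.
\]
We take $t=c_1/\log(2/\varpi)$ with $c_1$ small. This is admissible for large $N$, because $t\ge c_1/\log(2N)$ and $r\le N^{-1/(d-1)}$. The second quantity is then at most half the first lower bound, which concludes the proof.
\end{proof}

\end{document}
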